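\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\Lam}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
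\newcommand{\bs}{\backslash}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\diam}{diam}

\title{Every cubulable hyperbolic manifold is approximable by cubulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the action of a closed hyperbolic manifold group on $\Hy^n$ is a metric limit of geometric actions on $\CAT(0)$ cube complexes, as soon as the group has one such action. This replaces the hypotheses on dimension and arithmeticity in a theorem of Brody and Reyes by a necessary condition.

More generally, for every cubulable hyperbolic group we identify the closure of the cubulations in the space of metric structures: it is the closure of the metrics of negative type. The walls of the approximating cubulations record the sign changes of a slowly varying periodic Gaussian field.

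As consequences we approximate Gromov--Piatetski-Shapiro hybrids, and, for cubulable groups, actions on spaces with measured walls and convex-cocompact actions on real or complex hyperbolic spaces.
\end{abstract}

\maketitle

\section{Introduction}

A hyperbolic group usually has many geometric (that is, proper and cocompact isometric) actions on geodesic spaces. Any two are equivariantly quasi-isometric, and the best multiplicative constants measure how different they are. Following Futer and Wise \cite{FW}, an equivariant map $f:X\to Y$ between two such spaces is a \emph{$\lambda$-quasi-isometry} if there are $\lambda_1,\lambda_2,A>0$ with $\lambda_1\lambda_2=\lambda$ and
\begin{equation}\label{eq.qi}
\lambda_1^{-1}d_X(x,y)-A\le d_Y(fx,fy)\le \lambda_2d_X(x,y)+A\qquad\text{for all }x,y\in X.
\end{equation}

Two kinds of actions are especially well studied: those of uniform lattices on real hyperbolic space $\Hy^n$, and those on $\CAT(0)$ cube complexes with the combinatorial metric. A geometric action of the second kind is a \emph{cubulation}, and a group that has one is \emph{cubulable}. Brody and Reyes compared the two kinds, confirming a conjecture of Futer and Wise \cite[Conj.~7.8]{FW}.

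\begin{theorem}[Brody--Reyes \cite{BR}]\label{thm.BR}
Let $M=\G\bs\Hy^n$ be a closed hyperbolic manifold. If $n\le3$, or if $M$ is arithmetic of simplest type, then for each $\lambda>1$ some cubulation of $\G$ is $\lambda$-quasi-isometric to $\Hy^n$.
\end{theorem}

Their proof discretizes Crofton's formula, using closed hypersurfaces that equidistribute and are totally geodesic or nearly so. The hypotheses on $M$ supply these hypersurfaces. The argument given here needs no such hypersurfaces.

\subsection{Approximating hyperbolic manifolds}
Our first result shows that the only obstruction to approximation is the absence of cubulations.

\begin{theorem}\label{thm.manifold}
Let $M=\G\bs\Hy^n$ be a closed hyperbolic manifold of any dimension $n\ge2$. The following are equivalent.
\begin{enumerate}
\item $\G$ is cubulable.
\item For each $\lambda>1$, there is a compact non-positively curved cube complex $\cX$ homotopy equivalent to $M$, with a $\G$-equivariant $\lambda$-quasi-isometry from $\widetilde\cX$ to $\Hy^n$.
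\end{enumerate}
\end{theorem}

The manifolds in Theorem~\ref{thm.BR} satisfy (1) by \cite{BW,BHW}. So do the non-arithmetic hybrids of Gromov and Piatetski-Shapiro \cite[Prop.~9.1]{BHW}, whose approximability is asked about in \cite[Sec.~10]{BR}. Other examples are manifolds commensurable with reflection orbifolds \cite{NR}, and manifolds containing asymptotically geodesic hypersurfaces \cite[Thm.~1.3]{HJ}. Wise conjectures that (1) always holds \cite[Conj.~13.52]{Wise}. We do not settle that conjecture, but by Theorem~\ref{thm.manifold} it is equivalent to the validity of (2) for all $M$.

\subsection{Metric structures of negative type}
Let $G$ be a non-elementary hyperbolic group, possibly with torsion. Write $\cD_G$ for the set of left-invariant hyperbolic pseudo metrics on $G$ that are quasi-isometric to a word metric. For $d_1,d_2\in\cD_G$, let $\Delta(d_1,d_2)$ be the infimum of $\log\lambda$ such that the identity map $(G,d_1)\to(G,d_2)$ satisfies \eqref{eq.qi}. The associated metric space $(\sD_G,\Delta)$ is the space of \emph{metric structures} \cite{Furman,OR}. The orbit pseudo metrics of cubulations form a subset $\sD_G^{cub}$, and the points of its closure are called \emph{approximable by cubulations}.

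A pseudo metric $\psi$ has \emph{negative type} if $\sum_{i,j}c_ic_j\psi(x_i,x_j)\le0$ for all points $x_1,\dots,x_k$ and all real numbers $c_i$ with sum zero. Combinatorial metrics of $\CAT(0)$ cube complexes have negative type. Our main result is an asymptotic converse.

\begin{theorem}\label{thm.main}
Let $G$ be a cubulable non-elementary hyperbolic group. Every pseudo metric of negative type in $\cD_G$ is approximable by cubulations. Hence the closure of $\sD_G^{cub}$ equals the closure of the set of metric structures represented by pseudo metrics of negative type.
\end{theorem}

This implies Theorem~\ref{thm.manifold}, because real and complex hyperbolic distances have negative type by a theorem of Faraut and Harzallah \cite{FH}.

Robertson and Steger \cite{RS} used Gaussian fields to turn a kernel $\psi$ of negative type into measured walls. Those walls are not discrete, and they recover $\sqrt\psi$ rather than $\psi$. We start instead from a Gaussian field with covariance $e^{-\psi/N}$, for $N$ large, on a fixed cubulation $X$ of $G$. Along any geodesic it resembles an Ornstein--Uhlenbeck process with clock $\psi/N$. So its expected number of passages between two levels $\pm a$ is nearly proportional to $\psi$. Three steps turn this count into a cubulation.
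\begin{itemize}
\item[i)] We approximate the field by one whose samples are invariant under a finite index subgroup.
\item[ii)] We precompose it with a random self-map of $X$. This map rarely disturbs a geodesic, but it sends many hyperplanes to bounded sets, so the new field is almost constant on those hyperplanes.
\item[iii)] We mark a hyperplane $+$ or $-$ if the field stays above $a$ or below $-a$ along it. The interfaces between the two marks are quasiconvex walls, to which Sageev's construction \cite{Sageev} applies.
\end{itemize}

\subsection{Applications}
The first application answers another question from \cite[Sec.~10]{BR}.

\begin{corollary}\label{cor.walls}
Let a cubulable non-elementary hyperbolic group $G$ act on a space with measured walls, with orbit pseudo metric in $\cD_G$. Then this action is approximable by cubulations.
\end{corollary}

The second was proved in \cite{BR} for torsion-free subgroups of $\mathrm{PSL}(2,\mathbb C)$.

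\begin{corollary}\label{cor.cc}
Let a cubulable non-elementary hyperbolic group act convex-cocompactly on a real or complex hyperbolic space of any dimension. Then its action on the convex hull of the limit set is approximable by cubulations.
\end{corollary}

\subsection*{Organization}
Section~\ref{sec.prelim} collects facts about hyperbolic cube complexes. Sections~\ref{sec.periodic} and~\ref{sec.collapse} carry out steps i) and ii), and are independent of each other. Section~\ref{sec.markings} carries out step iii) and proves Theorem~\ref{thm.main}. Theorem~\ref{thm.manifold} and the corollaries are deduced in Section~\ref{sec.applications}, and Section~\ref{sec.questions} lists some questions.

\section{Preliminaries}\label{sec.prelim}

\subsection{Hyperbolic cube complexes}
Throughout, $X$ is a $\CAT(0)$ cube complex with a geometric action of a hyperbolic group $G$. We identify subcomplexes with their vertex sets, write $d$ for the combinatorial metric, and fix a vertex $o$. The \emph{carrier} $N(\fh)$ of a hyperplane $\fh$ consists of the endpoints of the edges dual to $\fh$. It is convex, and $\fh$ divides it into two convex \emph{sides}. A hyperplane \emph{crosses} a set if it separates two of its points.

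We use the following standard facts about a convex subcomplex $C$. Each vertex $x$ has a nearest point in $C$, its \emph{gate}, which lies on a geodesic from $x$ to any point of $C$. The hyperplanes separating the gates of $x$ and $y$ are those that cross $C$ and separate $x$ from $y$. If $C'$ is convex and meets $C$, then the gates of points of $C'$ lie in $C'$. In general, $d(C,C')$ is the number of hyperplanes separating $C$ from $C'$. The convex hull of the $R$-neighborhood of $C$ lies within $R\dim X$ of $C$. Finally, finitely many pairwise intersecting convex subcomplexes have a common vertex (the Helly property).

Let $[xy|zw]$ be the number of hyperplanes separating $\{x,y\}$ from $\{z,w\}$. There is an integer $b\ge1$ such that
\begin{equation}\label{eq.grid}
\min\{[xy|zw],[xz|yw]\}\le b\qquad\text{for all }x,y,z,w\in X.
\end{equation}
Indeed, neither number changes if we replace $y,z$ by their gates in the interval from $x$ to $w$, and then \eqref{eq.grid} is the four-point condition for hyperbolicity. Applying \eqref{eq.grid} to two points and their gates gives the next lemma.

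\begin{lemma}\label{lem.overlap}
Let $C,C'$ be convex with $d(C,C')>b$, and let $z,z'\in C$. Then at most $b$ of the hyperplanes separating $z$ from $z'$ cross $C'$.
\end{lemma}

Fix $r\ge4b$ such that $r$-local geodesics are uniform quasigeodesics, and have distinct endpoints unless they are constant \cite[III.H.1.13--1.14]{BH}. The same $b$ and $r$ work for all convex subcomplexes of $X$. A \emph{chain} is a sequence $C_0,\dots,C_m$ of convex subcomplexes in which consecutive terms intersect and
\[d(C_{i-1}\cap C_i,\,C_i\cap C_{i+1})>r\qquad\text{for }0<i<m.\]

\begin{lemma}\label{lem.chain}
Given a chain, any $y\in C_0$ and $y'\in C_m$ are joined by an $r$-local geodesic of length at least $(m-1)r$ that meets every $C_i$. In particular, $C_0\cap C_m=\emptyset$ if $m\ge2$.
\end{lemma}

\begin{proof}
Put $y_0=y$ and $y_{m+1}=y'$, and for $1\le i\le m$ let $y_i\in C_{i-1}\cap C_i$ be the gate of $y_{i-1}$ in $C_i$. Since $y_{i+1}\in C_i$, the point $y_i$ lies on a geodesic from $y_{i-1}$ to $y_{i+1}$. Also $d(y_i,y_{i+1})>r$ for $0<i<m$. Now join consecutive points by geodesics.
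\end{proof}

\subsection{Separability and labellings}
By Agol \cite{Agol} and Haglund--Wise \cite{HW}, a cubulable hyperbolic group is virtually torsion-free, and its quasiconvex subgroups are closed in the profinite topology. By Minasyan \cite{Min}, double cosets of quasiconvex subgroups are then closed as well.

\begin{definition}
Let $\G$ be a torsion-free group acting geometrically on $X$, such that no element exchanges the two sides of a hyperplane. An \emph{$L$-labelling} is a $\G$-invariant map from the hyperplanes to the vertices of a finite simplicial graph $\Lam$, with the following property. Two distinct hyperplanes whose carriers are within distance $L$ have distinct labels, and these labels are adjacent exactly when the hyperplanes cross.
\end{definition}

\begin{lemma}\label{lem.sep}
Let $L\ge0$.
\begin{enumerate}
\item Given a $G$-invariant locally finite family of convex subcomplexes, there is a finite index normal subgroup such that distinct members in the same orbit are more than $L$ apart.
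\item Some finite index subgroup $\G<G$ admits an $L$-labelling.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the members have cocompact, hence quasiconvex, stabilizers. There are finitely many orbits of pairs $C\ne C'$ with $d(C,C')\le L$. For each such pair the set $\{g:gC=C'\}$ is closed and misses the identity, so it misses some finite index normal subgroup. Intersect these subgroups.

For (2), let $\fh\ne\fk$ be non-crossing hyperplanes with carriers within distance $L$. The set of $g$ such that $g\fk$ equals or crosses $\fh$ is a finite union of double cosets of the two stabilizers. The set of $g$ exchanging the sides of $\fh$ is empty or a coset of a quasiconvex subgroup. As before, some torsion-free finite index normal subgroup $\G$ misses all these sets, and also puts distinct hyperplanes with carriers within distance $L$ in distinct orbits. Label each hyperplane by its $\G$-orbit, and join two orbits when they contain crossing hyperplanes.
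\end{proof}

Given a labelling, let $W$ be the right-angled Coxeter group generated by the vertices of $\Lam$, in which adjacent vertices commute. For $S\subset\Lam$, let $W_S$ be the subgroup generated by $S$, and let $\pr_S:W\to W_S$ be the retraction killing the other generators. Write $\lk(s)$ for the set of neighbors of $s$, and $\st(s)=\lk(s)\cup\{s\}$.

A vertex $x$ lies on at most one edge labelled $s$. Let $sx$ be the other end of that edge, or $x$ if there is none. Two edges at a vertex with adjacent labels span a square, so this defines an action of $W$ on the vertices of $X$. It commutes with the action of $\G$, and is a form of the canonical completion of \cite{HW}. The $W_S$-orbits are the convex subcomplexes obtained by cutting along all hyperplanes with label outside $S$. The carrier of an $s$-hyperplane is a $W_{\st(s)}$-orbit, and its sides are $W_{\lk(s)}$-orbits.

Let $w_x\in W$ be the product of the labels along any path from $o$ to $x$. Then
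\begin{equation}\label{eq.word}
x=w_x^{-1}o\qquad\text{and}\qquad w_{gx}=w_{go}w_x\quad\text{for }g\in\G.
\end{equation}

\subsection{Pseudo metrics}\label{subsec.psi}
Let $d_0\in\cD_G$, and let $\G<G$ be torsion-free of finite index. Pulling $d_0$ back by a $\G$-equivariant map $X\to\G$ gives a $\G$-invariant pseudo metric $\psi$ on $X$. Up to bounded errors, $\psi$ is $G$-invariant and $\psi(go,ho)=d_0(g,h)$. Elements of $\cD_G$ are roughly geodesic \cite{BHM}, so by the Morse lemma their Gromov products are coarsely comparable; see \cite[Sec.~2.4]{BR}. Hence there is $C_0\ge1$ such that for all $x,y,z\in X$,
\begin{gather}
C_0^{-1}d(x,y)-C_0\le\psi(x,y)\le C_0\,d(x,y),\label{eq.psi1}\\
0\le\psi(x,y)+\psi(y,z)-\psi(x,z)\le C_0\bigl(d(x,y)+d(y,z)-d(x,z)+1\bigr).\label{eq.psi2}
\end{gather}
If $d_0$ has negative type then so does $\psi$, and $e^{-\psi/N}$ is positive definite for all $N>0$ by Schoenberg's theorem.

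\section{Periodic Gaussian fields}\label{sec.periodic}

In this section $\G$ acts on $X$ with an $r$-labelling. A function on $X$ is \emph{periodic} if it is invariant under a finite index subgroup. Our goal is the following.

\begin{proposition}\label{prop.gauss}
Let $k$ be a real $\G$-invariant positive definite kernel on $X$, and let $R,\ep>0$. There is a centered Gaussian field $Y$ on $X$, all of whose samples are invariant under one finite index subgroup, such that $|\E[Y(x)Y(y)]-k(x,y)|\le\ep$ whenever $d(x,y)\le R$.
\end{proposition}

All representations below are unitary. We call one \emph{finite} if it has finite dimension and finite image. For a group $Q$, let $\cF(Q)$ be the class of representations $\pi$ with the following property: for all vectors $v_1,\dots,v_k$ there are finite representations $\rho_n$ and vectors $v_i^n$ with
\begin{equation}\label{eq.approx}
\langle\rho_n(g)v_i^n,v_j^n\rangle\longrightarrow\langle\pi(g)v_i,v_j\rangle\qquad\text{for all }g\in Q\text{ and all }i,j.
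\end{equation}
Allowing $\rho_n\in\cF(Q)$ gives the same class. It is closed under subrepresentations, sums, tensor products and pullbacks. The group $Q$ has \emph{property FD} if $\cF(Q)$ contains every representation. Lubotzky and Shalom \cite{LS} introduced this property and proved it for free and surface groups. Further cases, including $3$-manifold groups, appear in \cite{FFW}. We need the next statement only as a tool, and prove it in full because we know of no published reference.

\begin{proposition}\label{prop.FD}
The group $\G$ has property FD.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop.gauss} assuming Proposition~\ref{prop.FD}]
Write $k(x,y)=\langle v_x,v_y\rangle$ for an equivariant map $v$ into a representation. There are finitely many orbits of pairs with $d(x,y)\le R$. So there is an equivariant map $v'$ into a finite representation whose inner products are within $\ep$ of $k$ on these pairs. Put $Y(x)=\operatorname{Re}\langle v'_x,\omega\rangle$, where $\omega$ is a standard Gaussian vector in the underlying real space.
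\end{proof}

The rest of the section proves Proposition~\ref{prop.FD} by induction on the number of labels. We perturb a representation so that it contains finite representations of the stabilizers of the hyperplanes with one label, and then cut along those hyperplanes.

\subsection{Three lemmas on kernels}
Let $\cP$ be a $\G$-set. Let $(V_p)_{p\in\cP}$ be Hilbert spaces on whose disjoint union $\G$ acts by unitaries $V_p\to V_{gp}$. A \emph{realization} is an equivariant family of bounded operators $f_p$ from $V_p$ to a single representation of $\G$. By the usual GNS construction, every equivariant positive definite kernel $K(p,q):V_q\to V_p$ equals $f_p^*f_q$ for some realization.

\begin{lemma}\label{lem.forest}
Let $\cP$ be the vertex set of a forest whose edges carry contractions $a_{pq}=a_{qp}^*:V_q\to V_p$. Let $K(p,q)$ be the product of these along the path from $p$ to $q$, with $K(p,p)=1$, and with $K(p,q)=0$ if there is no path. Then $K$ is positive definite.
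\end{lemma}

\begin{proof}
On a finite tree, we construct isometries $f_p$ with $f_p^*f_q=K(p,q)$ one leaf at a time. When the leaf $q$ is attached to $p$, put $f_q=(f_pa_{pq},(1-a_{pq}^*a_{pq})^{1/2})$, with second coordinate in a new orthogonal summand.
\end{proof}

The next lemma prescribes inner products between nearby subcomplexes.

\begin{lemma}\label{lem.near}
Let $\cP$ be an invariant family of disjoint convex subcomplexes. There is $K_0>0$, depending only on $\cP$, with the following property. Suppose that equivariant operators $a_{pq}=a_{qp}^*:V_q\to V_p$ of norm at most $\delta$ are given for all $p,q$ with $d(p,q)\le r$. Then some realization satisfies
\[f_p^*f_p=K_0\delta+a_{pp},\qquad f_p^*f_q=a_{pq}\quad\text{if }0<d(p,q)\le r.\]
\end{lemma}

\begin{proof}
Rescale so that $\delta=1$. Let $p^+$ be the convex hull of the $r$-neighborhood of $p$. By Lemma~\ref{lem.sep}, there is a finite index normal subgroup $\G_0$ such that $d(p^+,q^+)>r$ whenever $p\ne q$ lie in the same $\G_0$-orbit. Let $E_1,\dots,E_k$ be the $\G_0$-orbits of unordered pairs with $0<d(p,q)\le r$. Regard each $E_j$ as a graph on $\cP$.

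The edges of $E_j$ run between two distinct $\G_0$-orbits. So along a non-backtracking path $p_0,\dots,p_m$ in $E_j$, the members $p_{i-1}$ and $p_{i+1}$ are distinct and in the same orbit. Thus $p_0^+,\dots,p_m^+$ is a chain, and $d(p_0,p_m)>r$ if $m\ge2$. It follows that $E_j$ is a forest, and that its kernel from Lemma~\ref{lem.forest} vanishes on the pairs in $E_i$ for $i\neq j$.

The sum of these $k$ kernels is $\G$-equivariant, since $\G$ permutes the $E_j$. Add the diagonal kernel $1+a_{pp}$ and take $K_0=k+1$.
\end{proof}

The third lemma prescribes inner products between subcomplexes that are far apart along a hyperplane. Fix $s\in\Lam$, and an invariant family $\cP$ of disjoint convex subcomplexes containing no $s$-edge. For a side $\kappa$ of an $s$-hyperplane, let $B(\kappa)$ be the set of $p\in\cP$ that meet $\kappa$.

\begin{lemma}\label{lem.far}
Let $c>0$, and let $\Psi_\kappa$ be an equivariant family of positive definite kernels on the sets $B(\kappa)$. Suppose that $\Psi_\kappa(p,p)=c$, and that $\Psi_\kappa(p,q)=0$ when $0<d(p\cap\kappa,q\cap\kappa)\le r$. Then some realization satisfies $f_p^*f_p=c$ for all $p$, and $f_p^*f_q=\Psi_\kappa(p,q)$ for all $\kappa$ and all $p,q\in B(\kappa)$.
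\end{lemma}

\begin{proof}
Rescale so that $c=1$. A \emph{route} is a chain $p_0,\kappa_1,p_1,\dots,\kappa_m,p_m$ alternating between members of $\cP$ and sides of $s$-hyperplanes. Distinct sides meeting one member of $\cP$ belong to distinct hyperplanes, so they are more than $r$ apart. Hence the chain condition at $p_i$ just says $\kappa_i\ne\kappa_{i+1}$. The \emph{weight} of the route is $\Psi_{\kappa_1}(p_0,p_1)\cdots\Psi_{\kappa_m}(p_{m-1},p_m)$, which is $1$ if $m=0$.

By Lemma~\ref{lem.chain} and local finiteness, there are finitely many routes with given ends. For a set $\cS$ of sides, let $K_\cS(p,q)$ be the total weight of the routes from $p$ to $q$ with all sides in $\cS$.

If both ends of a route with $m\ge1$ meet $\kappa$, then $m=1$ and $\kappa_1=\kappa$. Otherwise some $\kappa_i$ differs from $\kappa$. Take a maximal subroute containing $\kappa_i$ and not using $\kappa$. Both of its ends meet $\kappa$, and adding $\kappa$ at both ends gives a chain contradicting Lemma~\ref{lem.chain}. Consequently, the restriction of $K_\cS$ to $B(\kappa)$ is $\Psi_\kappa$ if $\kappa\in\cS$, and is the identity kernel if $\kappa\notin\cS$.

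It remains to show that $K_\cS$ is positive definite when $\cS$ is the set of all sides. By taking limits we may assume $\cS$ finite, and we induct on its size. Choose $\kappa\in\cS$ farthest from $o$, and put $\cS'=\cS\setminus\{\kappa\}$. Let $I$ be the set of $p\in B(\kappa)$ that meet some $\kappa'\in\cS'$, and let $u$ be the gate of $o$ in $\kappa$. We claim that
\begin{equation}\label{eq.foot}
d(u,p\cap\kappa)\le2b\qquad\text{for all }p\in I.
\end{equation}
Take $y'\in p\cap\kappa'$, and let $u'$ be the gate of $o$ in $\kappa'$. Let $y,v$ be the gates of $y',u'$ in $\kappa$. Then $y\in p$, and $d(y,v)\le b$ by Lemma~\ref{lem.overlap}. Exactly $d(u,v)$ hyperplanes cross $\kappa$ and separate $o$ from $u'$, so $[ou|u'v]\ge d(u,v)$. There are $d(o,u)\ge d(o,u')$ hyperplanes separating $o$ from $\kappa$, and at most $d(o,u')-d(u,v)$ of them separate $o$ from $u'$. So $[ou'|uv]\ge d(u,v)$ as well. Now \eqref{eq.grid} gives $d(u,v)\le b$, which proves \eqref{eq.foot}.

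Since $4b\le r$, both $\Psi_\kappa$ and $K_{\cS'}$ restrict to the identity kernel on the finite set $I$. Put $\cP'=\cP\setminus(B(\kappa)\setminus I)$. Take Hilbert spaces realizing $\Psi_\kappa$ on $B(\kappa)$ and $K_{\cS'}$ on $\cP'$. Amalgamate them along their common subspace $\bigoplus_{p\in I}V_p$, making the two complements orthogonal. The resulting positive definite kernel extends both kernels, and equals
\[\sum_{p_1\in I}\Psi_\kappa(p,p_1)K_{\cS'}(p_1,q)\qquad\text{for }p\in B(\kappa)\setminus I,\ q\in\cP'.\]
This kernel is $K_\cS$. Indeed, by \eqref{eq.foot}, any occurrence of $\kappa$ in a route has a neighbor outside $I$, and that neighbor must be an end of the route.
\end{proof}

\subsection{Perturbing representations along hyperplanes}
Fix $t\in\Lam$, and let $\cZ$ be the family of carriers of $t$-hyperplanes. They are pairwise more than $r$ apart. A family of operators indexed by vertices is \emph{$\delta$-flat} if the operators at adjacent vertices differ by at most $\delta$ in norm.

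\begin{proposition}\label{prop.flat}
For each $\ep>0$ there is $\delta>0$ such that the following holds for all representations $\cH$ of $\G$ and all families $(V_Z)_{Z\in\cZ}$. Let $T_x:V_Z\to\cH$, for $x\in Z\in\cZ$, be an equivariant $\delta$-flat family of isometries. Then there are a representation $\cH'$ and equivariant families of isometries
\[J_x:\cH\to\cH'\quad(x\in X),\qquad T'_Z:V_Z\to\cH'\quad(Z\in\cZ),\]
such that $J$ is $\ep$-flat and $\|T'_Z-J_xT_x\|\le\ep$ for all $x\in Z$.
\end{proposition}

\begin{proof}
We treat one label at a time. Suppose that $T$ is constant on $W_S$-orbits for some $S\subset\st(t)$, and let $s\in\st(t)\setminus S$. We will construct an $O(\delta^{1/4})$-flat family $J$ and equivariant isometries $T'_x$, constant on $W_{S\cup\{s\}}$-orbits, with $\|T'_x-J_xT_x\|=O(\delta^{1/4})$. The implied constants depend only on the labelled action. Then $T'$ is $O(\delta^{1/4})$-flat, so the proposition follows by iterating from $S=\emptyset$ and composing the families $J$.

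Let $\cP$ be the family of $W_S$-orbits in $\bigcup\cZ$. For $p\in\cP$ contained in $Z$, write $V_p=V_Z$, and write $T_p$ for the value of $T$ on $p$.

\emph{Step 1: normalizing nearby inner products.} If $d(p,q)\le r$, then $p,q$ lie in the same carrier and $\|1-T_p^*T_q\|\le r\delta$. Apply Lemma~\ref{lem.near} to the operators $1-T_p^*T_q$. Enlarge $\cH$, and replace $T_p$ by the isometry $(1+K_0r\delta)^{-1/2}(T_p,f_p)$. This moves $T_p$ by $O(\delta^{1/2})$. Now $T$ is $\theta^2$-flat for some $0<\theta=O(\delta^{1/4})$, and
\begin{equation}\label{eq.standard}
T_p^*T_q=(1+K_0r\delta)^{-1}\qquad\text{if }0<d(p,q)\le r.
\end{equation}

\emph{Step 2: matching the two sides of an $s$-hyperplane.} Let $\kappa$ be a side of an $s$-hyperplane, with opposite side $\bar\kappa$. For $p\in B(\kappa)$ there is a unique $\bar p\in B(\bar\kappa)$ with $\bar p\cap\bar\kappa=s(p\cap\kappa)$, and it lies in the same member of $\cZ$ as $p$. Define
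\[A_{\kappa,p}=\frac{\cos\theta\,T_p-T_{\bar p}}{\sin\theta},\qquad
\Theta=\begin{pmatrix}\cos\theta&-\sin\theta\\-\sin\theta&-\cos\theta\end{pmatrix}.\]
Then $\|A_{\kappa,p}\|=O(\theta)$, and $\Theta$ is a unitary involution of $\cH\oplus\cH$ with
\begin{equation}\label{eq.reflect}
\Theta(T_p,A_{\kappa,p})=(T_{\bar p},A_{\bar\kappa,\bar p}).
\end{equation}
By \eqref{eq.standard} and \eqref{eq.reflect}, we have $A_{\kappa,p}^*A_{\kappa,q}=A_{\bar\kappa,\bar p}^*A_{\bar\kappa,\bar q}$ whenever $d(p\cap\kappa,q\cap\kappa)\le r$, including when $p=q$.

The sets $(p\cap\kappa)\cup(\bar p\cap\bar\kappa)$ form an invariant family of disjoint convex subcomplexes, and any two within distance $r$ lie in the carrier of the same $s$-hyperplane. So we may apply Lemma~\ref{lem.near} to this family and the operators $-A_{\kappa,p}^*A_{\kappa,q}$. We obtain a representation $\cL$ and operators $A'_{\kappa,p}=A'_{\bar\kappa,\bar p}:V_p\to\cL$. Put $F_{\kappa,p}=(A_{\kappa,p},A'_{\kappa,p})$. The kernels $\Psi_\kappa(p,q)=F_{\kappa,p}^*F_{\kappa,q}$ satisfy the hypotheses of Lemma~\ref{lem.far} with $c=O(\theta^2)$. Let $f_p:V_p\to\cM$ be the realization given by that lemma.

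Let $U_\kappa:\cM\to\cH\oplus\cL$ be the partial isometry with $U_\kappa f_p=F_{\kappa,p}$ for $p\in B(\kappa)$, which vanishes on the orthogonal complement of the ranges of these $f_p$. The contractions
\[D_\kappa=(1_\cH\oplus U_{\bar\kappa}^*)(\Theta\oplus1_\cL)(1_\cH\oplus U_\kappa)\]
of $\cH\oplus\cM$ form an equivariant family. They satisfy $D_{\bar\kappa}=D_\kappa^*$ and $D_\kappa(T_p,f_p)=(T_{\bar p},f_{\bar p})$, and the compression of $D_\kappa$ to $\cH$ is $\cos\theta$.

\emph{Step 3: gluing.} Apply Lemma~\ref{lem.forest} to the tree dual to the $s$-hyperplanes. This gives a representation $\cH'$ and equivariant isometries $I_x:\cH\oplus\cM\to\cH'$. They change only across $s$-edges, and $I_{sx}^*I_x=D_\kappa$ for $x\in\kappa$. Put
\[J_x=I_x|_{\cH},\qquad T'_x=(1+c)^{-1/2}I_x(T_p,f_p)\quad\text{for }x\in p.\]
Across an $s$-edge we have $J_{sx}^*J_x=\cos\theta$ and $(T'_{sx})^*T'_x=1$. Since all these operators are isometries, $\|J_{sx}-J_x\|\le\theta$ and $T'_{sx}=T'_x$. Finally, $\|T'_x-J_xT_x\|=O(\theta)$.
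\end{proof}

\subsection{Finite representations of the Coxeter group}
The first lemma is the familiar discretization of actions of virtually free groups; compare \cite{LS} and the rational weights of \cite{Bowen}.

\begin{lemma}\label{lem.disc}
Let $\pi$ be a finite-dimensional representation of $W$ such that $\pi(W_{\Lam\setminus\{s\}})$ is finite for some $s$. Then $\pi\in\cF(W)$. Moreover, in \eqref{eq.approx} we can take $v_i^n$ to be fixed by each generator that fixes $v_i$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the unit sphere of $\pi$ with its uniform probability measure. The functions $\omega\mapsto\sqrt{\dim\pi}\,\langle v_i,\omega\rangle$ in $L^2(\Omega)$ have the same matrix coefficients as the $v_i$. Round their values to a fine finite grid. The resulting functions $h_i$ are fixed by each generator that fixes $v_i$. Choose a finite Borel partition $\mathcal A$ of $\Omega$ into sets of small diameter on which all $h_i$ are constant, and let $[\omega]$ be the part containing $\omega$.

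Let $F_0,F_1,F_2$ be the images of $W_{\lk(s)}$, $W_{\Lam\setminus\{s\}}$ and $W_{\st(s)}$, which are finite. For $j=1,2$, let $\mu_j$ be the law of $([g\omega])_{g\in F_j}\in\mathcal A^{F_j}$. Then $\mu_j$ is $F_j$-invariant, and $\mu_1,\mu_2$ have the same marginal on $\mathcal A^{F_0}$. These conditions are rational linear equations. So we can perturb the $\mu_j$ to rational probability measures with the same supports that still satisfy them.

Now $\mu_j$ is the image of the uniform measure on a finite free $F_j$-set $\Omega_j$ under an equivariant map, and we can arrange $|\Omega_1|=|\Omega_2|$. Both are free $F_0$-sets over $\mathcal A^{F_0}$ with fibers of equal sizes, so we can identify them as such. This gives an action of $W=W_{\Lam\setminus\{s\}}*_{W_{\lk(s)}}W_{\st(s)}$ on $\Omega_1$.

The coordinate at the identity is a map $\ell:\Omega_1\to\mathcal A$ whose law is close to that of $[\omega]$. For each generator $u$ and each $z\in\Omega_1$, we have $(\ell(z),\ell(uz))=([\omega],[u\omega])$ for some $\omega$. Hence the functions $h_i\circ\ell$ have the required invariance. Also $\ell(wz)$ is uniformly close to $w\ell(z)$ for each fixed $w\in W$. So their matrix coefficients converge to those of the $v_i$ as all choices become finer.
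\end{proof}

\begin{lemma}\label{lem.inv}
Let $\pi\in\cF(W)$ and $S\subset\Lam$. In \eqref{eq.approx} we can take $v_i^n$ to be $W_S$-invariant whenever $v_i$ is.
\end{lemma}

\begin{proof}
We induct on $|S|$. Choose $s\in S$ and approximations that work for $S\setminus\{s\}$. Write $\rho_n(s)=1-2P_n$, and let $U_n$ be the range of $P_n$. Add to $\rho_n$ a copy of $U_n$ on which $W$ acts through $\pr_{\lk(s)}$. Then redefine $s$ to be the reflection with $(-1)$-eigenspace
\[\{(\cos\theta_n\,u,\ \sin\theta_n\,u):u\in U_n\}.\]
This subspace is $W_{\lk(s)}$-invariant, so we get a representation $\rho_n'$ of $W$. The operator of $s$ has moved by $O(\theta_n)$.

If $v_i$ is $W_S$-invariant then $P_nv_i^n\to0$, and the vector $(v_i^n,-\cot\theta_n\,P_nv_i^n)$ is fixed by $\rho_n'(W_S)$. For the other indices use $(v_i^n,0)$. If $\theta_n\to0$ slowly enough, then \eqref{eq.approx} still holds. Now apply Lemma~\ref{lem.disc} to each $\rho_n'$.
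\end{proof}

\begin{lemma}\label{lem.rank}
Let $t\in\Lam$, and put $W'=W_{\Lam\setminus\{t\}}$ and $C=W_{\lk(t)}$. Let $\varrho$ be a representation of $W$ with $\varrho|_{W'}\in\cF(W')$. If the $(-1)$-eigenspace $U$ of $\varrho(t)$ is a finite representation of $C$, then $\varrho\in\cF(W)$.
\end{lemma}

\begin{proof}
Let $\pi$ be a representation of $W$ on $\cH$, and let $H$ be a self-adjoint operator commuting with $\pi(C)$. Write $\pi^H$ for the representation obtained by replacing $\pi(t)$ with $e^{iH}\pi(t)e^{-iH}$. We claim that if $\pi\in\cF(W)$ and the range of $H$ is a finite representation $\sigma$ of $C$, then $\pi^H\in\cF(W)$.

The claim implies the lemma. Indeed, let $\pi$ be the sum of $\varrho\circ\pr_{\Lam\setminus\{t\}}$ and a copy of $U$ on which $W$ acts through $\pr_{\st(t)}$. Then $\pi\in\cF(W)$. Choose a multiple $H$ of the projection onto the antidiagonal of $U\oplus U$ so that $e^{iH}$ exchanges the two copies. Then $\pi^H$ contains $\varrho$.

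To prove the claim, suppose first that $\sigma$ is trivial. Include an orthonormal eigenbasis of the range of $H$ among the vectors $v_i$. By Lemma~\ref{lem.inv} we can approximate this basis by $C$-invariant vectors, which we orthonormalize. With the same eigenvalues they define operators $H_n$. The matrix coefficients of $\pi^H$ are polynomials in those of $\pi$, so they are limits of those of $\rho_n^{H_n}$. The latter representations lie in $\cF(W)$ by Lemma~\ref{lem.disc}.

In general, let $\tau$ be the regular representation of the finite group $F=\sigma(C)$, viewed as a representation of $W$ through $\pr_{\lk(t)}$. The operator $H'=\sum_{f\in F}fH\otimes\tau(f)$ is self-adjoint of finite rank, and its range consists of $C$-invariant vectors of $\pi\otimes\tau$. By the first case,
\[\pi'=(\pi\otimes\tau)^{H'/m}\otimes\tau\in\cF(W)\qquad\text{for every }m\ge1.\]
Embed $\cH$ in $\pi\otimes\tau\otimes\tau$ using the invariant vector $|F|^{-1/2}\sum_f\delta_f\otimes\delta_f$. The compression of $H'\otimes1$ to $\cH$ is $H$. Thus $\cH$ is a $W'$-subrepresentation of $\pi'$, and the compression of $\pi'(t)$ to $\cH$ is
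\[e^{iH/m}\pi(t)e^{-iH/m}+O(m^{-2}),\]
with a constant depending only on $|F|\,\|H\|$. Repeat the construction with $\pi'$ and the same $H$, extended by zero. After $m$ repetitions, the compression of $t$ to the original $\cH$ is $\pi^H(t)+O(1/m)$. As $\pi^H(t)$ is unitary, $t$ acts on $\cH$ within $O(m^{-1/2})$ of $\pi^H(t)$. Letting $m\to\infty$ proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.FD}]
We induct on $|\Lam|$. If $\Lam$ is empty then $\G$ is trivial, so fix $t\in\Lam$. By induction, the stabilizer of each $W_{\Lam\setminus\{t\}}$-orbit has FD. So does the stabilizer $\G_Z$ of each $Z\in\cZ$, since it acts geometrically on a side of $Z$.

For a representation $\pi$ of $\G$ on $\cH$, let $\hat\pi$ be the representation of $W$ on the equivariant functions $\xi:X\to\cH$ given by $(\hat\pi(w)\xi)(x)=\xi(w^{-1}x)$. The inner product is summed over $\G\bs X$. If $\pi$ is finite then so is $\hat\pi$, and therefore $\pi\in\cF(\G)$ implies $\hat\pi\in\cF(W)$. Applying this to each $W_{\Lam\setminus\{t\}}$-orbit gives
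\begin{equation}\label{eq.induction}
\hat\pi|_{W_{\Lam\setminus\{t\}}}\in\cF(W_{\Lam\setminus\{t\}})\qquad\text{for every }\pi.
\end{equation}
By \eqref{eq.word}, the pullback of $\hat\pi$ under $g\mapsto w_{go}$ contains $\pi$, as the functions supported on $\G o$. So it suffices to prove that $\hat\pi\in\cF(W)$. Fix vectors $\xi_1,\dots,\xi_k$, an integer $R$ and $\ep>0$. Let $\Xi=\{\hat\pi(w)\xi_i:|w|\le R,\ 1\le i\le k\}$.

Consider one $Z$ from each $\G$-orbit in $\cZ$. Let $Q\subset Z$ be a set of representatives for the $\G_Z$-orbits, and let $F=\{g\in\G_Z:d(Q,gQ)\le1\}$. Let $\cH_0$ be the span of the vectors $\xi(x)$ with $\xi\in\Xi$ and $x\in Q$, and let $\cH_{j+1}$ be the span of $\pi(F)\cH_j$. Let $P$ be the average of the projections onto $\cH_0,\dots,\cH_{m-1}$. For $g\in F=F^{-1}$ we have $\pi(g)P\pi(g)^{-1}\le P+1/m$, so $\|[\pi(g),P]\|\le1/m$.

Since $\G_Z$ has FD, there are a finite representation $\sigma_Z$ on a space $V_Z$ and an isometry $\iota:\cH_m\to V_Z$, such that $\sigma_Z(g)\iota-\iota\pi(g)$ has norm at most $1/m$ on $\cH_{m-1}$ for $g\in F$. The contraction $a=\iota P$ intertwines each $g\in F$ up to $2/m$. Hence the isometry
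\[T=(a^*,(1-aa^*)^{1/2}):V_Z\to\cH\oplus V_Z\]
intertwines each $g\in F$ up to an error tending to zero as $m\to\infty$; to see this, approximate the square root uniformly by polynomials. Also $T\iota v=(v,0)$ for $v\in\cH_0$.

Enlarge $\cH$ by the representations induced from the $\sigma_Z$, so that $T$ takes values in $\cH$. Put $T_x=T$ for $x\in Q$ and extend equivariantly. The range of $T_x$ contains $\xi(x)$ for all $\xi\in\Xi$. For $m$ large, Proposition~\ref{prop.flat} applies and gives a representation $\pi'$ with families $J$ and $T'$.

Let $U$ be the space of vectors of $\hat\pi'$ that vanish off $\bigcup\cZ$ and take values in $T'_ZV_Z$ on each $Z$. It is a finite representation of $W_{\st(t)}$. Define $\varrho$ from $\hat\pi'$ by letting $t$ act as before on $U$ and trivially on $U^\perp$. By \eqref{eq.induction} and Lemma~\ref{lem.rank}, $\varrho\in\cF(W)$.

The isometry $(\hat J\xi)(x)=J_x\xi(x)$ intertwines $\hat\pi$ and $\hat\pi'$ up to $\ep$ on generators. For $\xi\in\Xi$, the vector $\hat J\xi$ is within $\ep\|\xi\|$ of the sum of a vector in $U$ and a function vanishing on $\bigcup\cZ$. On such sums $\varrho(t)=\hat\pi'(t)$. Therefore
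\[\|\varrho(w)\hat J\xi_i-\hat J\hat\pi(w)\xi_i\|\le3R\ep\|\xi_i\|\qquad\text{for }|w|\le R.\]
Since $R$ and $\ep$ were arbitrary, $\hat\pi\in\cF(W)$.
\end{proof}

\section{Collapsing hyperplanes}\label{sec.collapse}

Put $\ell=(b+3)\dim X$. By Dilworth's theorem, a geodesic of length $\ell$ crosses $b+3$ pairwise disjoint hyperplanes. So it crosses two hyperplanes whose carriers are more than $b$ apart. From now on we fix a finite index subgroup $\G<G$ with a $(2\ell+r)$-labelling, and a pseudo metric $\psi$ as in Subsection~\ref{subsec.psi}.

\begin{definition}
A map $\phi:X\to X$ of vertices is \emph{lazy} if $\phi(sx)\in\{\phi(x),s\phi(x)\}$ for all $s\in\Lam$ and $x\in X$, and the map $x\mapsto\G\phi(x)$ is periodic. A vertex $x$ is \emph{regular} if $\phi(x)\in\G x$. A hyperplane $\fk$ is \emph{collapsed} if $\diam\phi(N(\fk))\le2b$.

A random lazy map always takes finitely many values. It has \emph{defect at most $p$} if each vertex is irregular with probability at most $p$.
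\end{definition}

A lazy map is $1$-Lipschitz and sends $W_S$-orbits into $W_S$-orbits. Adjacent vertices lie in distinct $\G$-orbits, because $\G$ does not invert hyperplanes. This has two consequences. First, on a connected set of regular vertices, $\phi$ agrees with a single element of $\G$. Second, $\phi\circ g=\alpha(g)\circ\phi$ for a homomorphism $\alpha$ from a finite index subgroup to $\G$. Hence precomposition with $\phi$ preserves periodicity, and compositions of lazy maps are lazy.

This section proves two statements. A small defect is enough to collapse many hyperplanes, and a small defect hardly changes distances.

\begin{proposition}\label{prop.collapse}
For each $\beta>0$ there is $M\ge1$ such that, for all large $N$, some random lazy map with defect at most $M/N$ has the following property. Each geodesic of length $N$ crosses a collapsed hyperplane with probability at least $1-\beta$.
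\end{proposition}

\begin{proposition}\label{prop.distance}
Let $\Phi_N$ be random lazy maps with defect $O(1/N)$, and let $x_N,y_N$ be vertices with $d(x_N,y_N)=O(N)$. Then
\[\frac{\psi(\Phi_Nx_N,\Phi_Ny_N)-\psi(x_N,y_N)}N\longrightarrow0\quad\text{in probability.}\]
\end{proposition}

\subsection{Constructing lazy maps}
The basic map switches at random between the identity and the canonical retraction of Haglund and Wise onto a carrier \cite{HW}. Our description of that retraction follows Shepherd's imitator construction \cite{Shepherd}.

\begin{lemma}\label{lem.basic}
There is $c>0$ such that, for every $N\ge\ell$, some random lazy map with defect at most $1/N$ has the following property. Each geodesic of length $N$ crosses a collapsed hyperplane with probability at least $c$.
\end{lemma}

\begin{proof}
Choose uniformly a label $t$ and a vertex $z$ from a set of representatives for $\G\bs X$. Let $q$ be the number of choices. Define
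\[\zeta(x)=\pr_{\st(t)}(w_x)^{-1}z.\]
Thus $\zeta$ copies the steps with label in $\st(t)$ and ignores the others. It is lazy by \eqref{eq.word}. Call a $t$-hyperplane \emph{synchronized} if its carrier contains a $\zeta$-regular vertex. In that case $\zeta$ agrees with an element of $\G$ on the whole carrier. Since $W$ permutes $\G\bs X$, every hyperplane is synchronized for some choice of $(t,z)$.

Cut $X$ along the synchronized hyperplanes into convex regions. By Lemma~\ref{lem.sep}, some finite index subgroup preserves $x\mapsto\G\zeta(x)$ and puts distinct regions within distance $N$ in distinct orbits. Declare each orbit of regions \emph{active} independently with probability $1/N$. Define $\phi=g_R\circ\zeta$ on an active region $R$, and $\phi=g_R$ on an inactive one. Here the $g_R\in\G$ are chosen successively along the dual tree, so that the formulas for adjacent regions agree on the carrier between them. Then $\phi$ is lazy. Vertices of inactive regions are regular, so the defect is at most $1/N$.

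Suppose that a geodesic of length $\ell$ crosses $\fh$ and then $\fk$, with $d(N(\fh),N(\fk))>b$. Suppose also that $\fh$ is synchronized, and that the region $R$ entered after $\fh$ is active. We claim that $\fk$ is collapsed.

The label $u$ of $\fk$ is not in $\st(t)$, and the geodesic crosses no other $t$-hyperplane. So $N(\fk)\subset R$. Composing with an element of $\G$, assume that $\zeta$ is the identity on $N(\fh)$. Let $y\in N(\fk)$ lie on the geodesic, and put $y'=\zeta(y)$. Then $y'\in N(\fh)$, $d(y,y')\le2\ell$, and
\[\zeta(N(\fk))\subset W_{\lk(t)\cap\lk(u)}\,y'\subset N(\fh).\]
Suppose this convex orbit had a point at distance $b+1$ from $y'$. The $b+1$ hyperplanes separating that point from $y'$ have labels in $\lk(u)$, and carriers within $2\ell+r$ of $N(\fk)$. So they all cross $\fk$, contrary to Lemma~\ref{lem.overlap}. This proves the claim.

A geodesic of length $N$ contains at least $N/(2\ell)$ non-overlapping segments of length $\ell$. Choose a pair $\fh,\fk$ as above in each. Some choice of $(t,z)$ synchronizes at least $N/(2\ell q)$ of these hyperplanes $\fh$. The regions entered after them are distinct and within distance $N$, so they are active independently. We can take $c=q^{-1}(1-e^{-1/(2\ell q)})$.
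\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.collapse}]
The identity works for $\beta=1$, so it suffices to pass from $\beta$ to $(1-c/2)\beta$. Let $\Phi$ and $M$ work for $\beta$. Fix an integer $M'\ge4M/(c\beta)$. Let $\phi$ be an independent map given by Lemma~\ref{lem.basic} for $N'=\lfloor N/(2M')\rfloor$. Then $\phi\circ\Phi$ has defect at most $M/N+1/N'$, and it collapses every hyperplane that $\Phi$ collapses.

Fix a geodesic of length $N$. By Markov's inequality, outside an event of probability $c\beta/2$ it has fewer than $M'$ vertices that are irregular for $\Phi$. For large $N$ it then contains a segment of length $N'$ on which $\Phi$ agrees with some $g\in\G$. For each hyperplane $\fk$ crossing this segment, $\Phi(N(\fk))\subset N(g\fk)$. So, conditionally on such a $\Phi$, the map $\phi\circ\Phi$ collapses one of them with probability at least $c$. The probability of failure is therefore at most $c\beta/2+(1-c)\beta$.
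\end{proof}

\subsection{Absence of backtracking}
Changing a few steps of a geodesic could make a long part of its image cancel. The next lemma will show that this can happen at very few places.

\begin{lemma}\label{lem.square}
For all $g\in\G$ and $x\in X$ we have $d(x,g^2x)\ge d(x,gx)$.
\end{lemma}

\begin{proof}
The metric $d$ is the sum over $s\in\Lam$ of the distances in the trees dual to the $s$-hyperplanes, and $g$ acts on each tree without inversions. In a tree, the inequality can fail only if $g^2$ fixes an edge that $g$ moves. Then $g^2\ne1$ would preserve two carriers more than $b$ apart. It would also preserve the set of gates of one in the other, which is finite by Lemma~\ref{lem.overlap}. This is impossible, because $\G$ is torsion-free and acts properly.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.distance}]
It suffices to prove the conclusion along a subsequence of any given subsequence. Put $n=d(x_N,y_N)$ and assume $n/N\to T$. Choose geodesics $\gamma_N:\{0,\dots,n\}\to X$ from $x_N$ to $y_N$. For $u\in[0,T]$, write $x(u)=\gamma_N(\min\{n,\lfloor uN\rfloor\})$.

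Call $u\in[\eta,T-\eta]$ an \emph{$\eta$-mirror} if there are $g=g_N\in\G$ with
\[d(g\,x(u-v),x(u+v))=o(N)\qquad\text{for each }v\in[0,\eta].\]
Suppose that $u_1<u_2<u_3$ are $\eta$-mirrors with elements $g_1,g_2,g_3$, and that $u_3-u_1\le\eta/2$. Reversing the geodesics if necessary, assume $v:=u_2-u_1\le u_3-u_2$. Let $w\in\{u_3,u_3-2v\}$. Up to errors $o(N)$, applying $g_3$, $g_2^{-1}$ and $g_1$ in turn gives
\[x(w)\longmapsto x(2u_3-w)\longmapsto x(w-2u_3+2u_2)\longmapsto x(2u_3-2v-w).\]
So $g_1g_2^{-1}g_3$ exchanges $x(u_3)$ and $x(u_3-2v)$ up to $o(N)$, contradicting Lemma~\ref{lem.square}. Hence for each $\eta>0$ there are finitely many $\eta$-mirrors. The set of all mirrors is therefore countable. Note that it is not random.

Let $\Pi_N$ be the sum of unit masses at the points $i/N$ for which $\gamma_N(i)$ is irregular. Let $D_N(u,v)=d(\Phi_Nx(u),\Phi_Nx(v))/N$. The masses of the $\Pi_N$ have bounded expectation, and the $D_N$ are Lipschitz up to errors $O(1/N)$. After passing to a subsequence and using Skorokhod's representation theorem, we can assume that almost surely $\Pi_N\to\Pi$ weakly and $D_N\to D$ uniformly. The expectation of $\Pi$ is bounded by a multiple of Lebesgue measure. So almost surely $\Pi$ consists of finitely many atoms, none of which is a mirror.

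Consider an open interval free of atoms. On each compact subinterval, and for large $N$, the map $\Phi_N$ agrees along $x(\cdot)$ with a single element of $\G$. Since $X$ is hyperbolic, $D$ is $0$-hyperbolic. Thus $D$ describes a unit speed path in a real tree that is geodesic between atoms. If this path were not geodesic, there would be an atom $u$ with $D(u-v,u+v)=0$ for all small $v$. Comparing the elements of $\G$ on the two sides of $u$ would show that $u$ is a mirror. Therefore $D(0,T)=T$, that is,
\[n-d(\Phi_Nx_N,\Phi_Ny_N)=o(N).\]

Finally, cut $\gamma_N$ into boundedly many pieces, each of which is a single edge or consists of regular vertices. The map $\Phi_N$ changes the $\psi$-distance between the ends of each piece by at most $C_0$. By \eqref{eq.psi2} and the last display, $\psi$ is additive over these pieces up to $o(N)$, both along $\gamma_N$ and along its image. The conclusion follows.
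\end{proof}

\section{From sign changes to cubulations}\label{sec.markings}

In this section we prove Theorem~\ref{thm.main}. Let $d_0\in\cD_G$ have negative type, and keep $\G$ and $\psi$ as in Section~\ref{sec.collapse}. For a geodesic $\gamma$, write $\psi(\gamma)$ for the $\psi$-distance between its ends.

\subsection{Cubulations dual to markings}

\begin{definition}
A \emph{marking} is a map $\mu$ from the hyperplanes of $X$ to $\{+,-,0\}$, invariant under a finite index subgroup of $G$, such that no positive hyperplane crosses a negative one. For a geodesic $\gamma$, let $\ch_\mu(\gamma)$ be the number of sign changes in the sequence of non-zero marks along $\gamma$.
\end{definition}

\begin{proposition}\label{prop.dual}
Let $\mu$ be a random marking taking finitely many values. Suppose that there are $\alpha_1,\alpha_2,A>0$ such that
\[\alpha_1\psi(\gamma)-A\le\E\ch_\mu(\gamma)\le\alpha_2\psi(\gamma)+A\]
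for every geodesic $\gamma$. Then $d_0$ is at distance at most $\log(\alpha_2/\alpha_1)$ from $\sD_G^{cub}$.
\end{proposition}

\begin{proof}
Average the law of $\mu$ over its finitely many $G$-translates. This changes only $A$. Next, perturb the probabilities to rational numbers, keeping the $G$-invariance and the support. This changes $\alpha_1,\alpha_2$ arbitrarily little. So we may assume that $\mu$ is uniform on a finite $G$-invariant list of markings, with repetitions allowed.

Fix a marking, and cut $X$ along its positive and negative hyperplanes into convex regions. For a region $R$, let $U_R$ be the set of vertices separated from $R$ by a positive hyperplane dual to an edge leaving $R$. We claim that the edges with exactly one end in $U_R$ are precisely the positive edges leaving $R$.

Positive edges leaving $R$ clearly have this property. Conversely, let an edge join $x\notin U_R$ to a vertex of $U_R$. It is dual to a positive hyperplane $\fk$ whose carrier meets $R$. If $x\notin R$, then $x$ is separated from $R$ by a hyperplane dual to an edge leaving $R$, and this hyperplane must be negative. It separates two points of $N(\fk)$, so it crosses $\fk$. This contradiction proves the claim.

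When $U_R\ne\emptyset$, take $\{U_R,X\setminus U_R\}$ as a wall. By the claim, this wall does not separate the ends of a geodesic that misses $R$. If the geodesic enters and leaves $R$, then the wall separates its ends exactly when the signs at entry and exit differ. So the number of walls of this marking that separate the ends of $\gamma$ is within $2$ of $\ch_\mu(\gamma)$.

Apply Sageev's construction \cite{Sageev,HrW} to the set of walls of all markings in the list. Then subdivide, so that each wall gives as many parallel hyperplanes as it has occurrences. We obtain an action of $G$ on a $\CAT(0)$ cube complex $\widetilde\cX$ and an equivariant map $X\to\widetilde\cX$. Up to a bounded error, the distance between the images of the ends of $\gamma$ is a fixed multiple of $\E\ch_\mu(\gamma)$. It remains to check that the action is geometric.

Suppose two regions, possibly of different markings, are disjoint. Then a hyperplane of $X$ separates them. By the claim, each of its halfspaces lies on one side of the wall of the region in the other halfspace. So the two walls do not cross. By the Helly property, the regions of finitely many pairwise crossing walls therefore share a vertex. Each vertex lies in one region per marking. Hence pairwise crossing families have bounded size and fall into finitely many $G$-orbits. Maximal cubes of Sageev's complex correspond to maximal such families, so the action is cocompact. Orbit maps are quasi-isometric embeddings since $\alpha_1>0$, so vertex stabilizers are finite and the action is proper.
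\end{proof}

\subsection{Counting passages}
Let $f$ be a continuous function on a compact interval, and let $a>0$. Let $c_a(f)$ be the largest $k$ for which there are $u_0<\dots<u_k$ with $|f(u_i)|>a$ and with the signs of the $f(u_i)$ alternating. Put $c_a(f)=0$ if $|f|\le a$. If $f_n\to f$ uniformly and $0<\eta<a$, then
\begin{equation}\label{eq.semi}
c_a(f)\le\liminf c_a(f_n)\le\limsup c_a(f_n)\le c_{a-\eta}(f).
\end{equation}
On $[0,1]$ we have $c_a(f)\le(\|f\|_{1/4}/2a)^4$, where $\|f\|_{1/4}$ is the H\"older seminorm of exponent $1/4$. By Kolmogorov's continuity theorem, if $f$ is a continuous centered Gaussian process with
\begin{equation}\label{eq.kolm}
\E(f(u)-f(v))^2\le C|u-v|,
\end{equation}
then each moment of $\|f\|_{1/4}$, and hence of $c_a(f)$, is bounded in terms of $C$ and $a$.

Let $\mathsf O$ be the stationary Ornstein--Uhlenbeck process, with covariance $e^{-|u-v|}$. When two intervals are concatenated, $c_a$ exceeds the sum of its two values by $0$ or $1$. So Fekete's lemma gives $\nu_a\in(0,\infty)$ with
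\begin{equation}\label{eq.rate}
\nu_aT-1\le\E\,c_a(\mathsf O|_{[0,T]})\le\nu_aT\qquad\text{for all }T>0.
\end{equation}
The function $a\mapsto\nu_a$ is monotone. We fix a point $a>0$ at which it is continuous.

\begin{proposition}\label{prop.block}
Let $T\ge1$ and $0<\eta<a$. For all large $N$ there is a random marking $\mu$, taking finitely many values, such that
\[\nu_{a+\eta}T-3\le\E\ch_\mu(\gamma)\le\nu_{a-\eta}T+1\]
for every geodesic $\gamma$ with $TN\le\psi(\gamma)\le TN+C_0$.
\end{proposition}

\begin{proof}
Let $\beta>0$ be small; it will be chosen independently of $N$. Proposition~\ref{prop.collapse} gives a random lazy map $\Phi$ with defect $O(1/N)$, such that each geodesic of length $\lfloor\beta N\rfloor$ crosses a collapsed hyperplane with probability at least $1-\beta^2$. Proposition~\ref{prop.gauss} gives an independent periodic Gaussian field $Y$ whose covariance is within $1/N$ of $e^{-\psi/N}$ at distances up to $N^2$. At those distances, \eqref{eq.psi1} implies
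\begin{equation}\label{eq.incr}
\E(Y(x)-Y(y))^2\le(2C_0+4)\,d(x,y)/N.
\end{equation}

Mark a hyperplane $+$ if $Y\circ\Phi>a$ on its whole carrier, $-$ if $Y\circ\Phi<-a$ on its whole carrier, and $0$ otherwise. Crossing hyperplanes have intersecting carriers, so they cannot get opposite signs. All samples of $Y\circ\Phi$ are invariant under one finite index subgroup. So this is a random marking $\mu$ with finitely many values.

Let $\gamma=(x_0,\dots,x_n)$ be as in the statement. By \eqref{eq.psi1}, $n$ is comparable to $N$. Let $f$ be the piecewise linear function on $[0,1]$ with $f(i/n)=Y(\Phi x_i)$. Conditionally on $\Phi$, it is Gaussian and satisfies \eqref{eq.kolm}, with $C$ independent of $N$, $\beta$, $\Phi$ and $\gamma$. We first show that for suitable $\beta$ and all large $N$,
\begin{equation}\label{eq.sandwich}
\E\,c_{a+\eta}(f)-1\le\E\ch_\mu(\gamma)\le\E\,c_a(f).
\end{equation}

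The upper bound is immediate. For the lower bound, cut $\gamma$ into $O(1/\beta)$ segments with lengths between $\lfloor\beta N\rfloor$ and $2\beta N$. Let $\mathcal E$ be the event that each segment crosses a collapsed hyperplane, and that $Y$ oscillates by less than $\eta$ on the $2b$-neighborhood of the $\Phi$-image of each segment. The first condition fails with probability $O(\beta)$. Along the image of a segment, $Y$ oscillates by $O(\beta^{1/4})\|f\|_{1/4}$. By \eqref{eq.incr} and a union bound over $O(N)$ Gaussian variables, the maximum of $|Y(y)-Y(\Phi x_i)|$ over all $i,y$ with $d(y,\Phi x_i)\le2b$ tends to zero in probability. So the probability that $\mathcal E$ fails is as small as we like, uniformly in $\gamma$, once $\beta$ is small and then $N$ is large.

On $\mathcal E$, a segment containing a vertex where $Y\circ\Phi>a+\eta$ crosses a positive hyperplane. Likewise a segment containing a vertex where $Y\circ\Phi<-a-\eta$ crosses a negative one. No segment contains vertices of both kinds. Thus $\ch_\mu(\gamma)\ge c_{a+\eta}(f)$ on $\mathcal E$. The second moment of $c_{a+\eta}(f)$ is uniformly bounded, so the Cauchy--Schwarz inequality gives \eqref{eq.sandwich} for a suitable $\beta$, which we now fix.

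Suppose the proposition fails for geodesics $\gamma_N$ along a sequence $N\to\infty$. By \eqref{eq.psi1} and \eqref{eq.psi2}, after passing to a subsequence there is a continuous non-decreasing surjection $\tau:[0,1]\to[0,T]$ with
\[\psi(x_{\lfloor un\rfloor},x_{\lfloor vn\rfloor})/N\longrightarrow|\tau(u)-\tau(v)|\qquad\text{for all }u,v.\]
By Proposition~\ref{prop.distance}, the covariance of $f(u)$ and $f(v)$, conditionally on $\Phi$, converges in probability to $e^{-|\tau(u)-\tau(v)|}$. The H\"older bounds give tightness, so $f$ converges in law to $\mathsf O\circ\tau$ in the uniform topology. Reparametrizing by $\tau$ does not change the counts $c_a$. By \eqref{eq.semi}, \eqref{eq.rate} and the uniform moment bounds,
\[\liminf\E\,c_{a+\eta}(f)\ge\nu_{a+\eta}T-1,\qquad\limsup\E\,c_a(f)\le\nu_{a-\eta}T.\]
Together with \eqref{eq.sandwich}, this contradicts the choice of $\gamma_N$.
\end{proof}

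\begin{proof}[Proof of Theorem~\ref{thm.main}]
Take $\mu$ from Proposition~\ref{prop.block}. Cut an arbitrary geodesic $\gamma$ into blocks, ending each block when the $\psi$-distance from its start first reaches $TN$. This gives $k$ blocks to which the proposition applies, and a remainder of length bounded independently of $\gamma$. By \eqref{eq.psi2},
\[|\psi(\gamma)-kTN|\le C_0k+O(1).\]
Also, $\ch_\mu(\gamma)$ exceeds the sum of its values on the blocks by a number between $0$ and $k+O(1)$. So for large $T$ and $N$, Proposition~\ref{prop.dual} applies with
\[\alpha_1=\frac{\nu_{a+\eta}T-3}{TN+C_0},\qquad\alpha_2=\frac{\nu_{a-\eta}T+2}{TN-C_0}.\]
Choosing $\eta$ small, then $T$ large, and then $N$ large, we make $\alpha_2/\alpha_1$ arbitrarily close to $1$. Hence $d_0$ is approximable by cubulations.

For the last assertion, note that a combinatorial metric is the sum over hyperplanes of the kernels $(1_U(x)-1_U(y))^2$, where $U$ is a halfspace. So it has negative type.
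\end{proof}

\section{Proof of applications}\label{sec.applications}

\begin{proof}[Proof of Corollary~\ref{cor.walls}]
A wall pseudo metric is an integral of kernels of the form $(1_U(x)-1_U(y))^2$. So it has negative type, and Theorem~\ref{thm.main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.cc}]
The action on the convex hull is geometric, so its orbit pseudo metric lies in $\cD_G$. It has negative type by \cite{FH}, and Theorem~\ref{thm.main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.manifold}]
Clearly (2) implies (1). Assume (1), and let $\lambda>1$. By Corollary~\ref{cor.cc}, there is a cubulation $\widetilde\cX$ whose metric structure is at distance less than $\log\lambda$ from that of $\Hy^n$. Since $\G$ is torsion-free, it acts freely on $\widetilde\cX$. So $\cX=\G\bs\widetilde\cX$ is a compact non-positively curved cube complex, and it is homotopy equivalent to $M$ because both are aspherical with fundamental group $\G$. A lift of the homotopy equivalence is equivariant and satisfies \eqref{eq.qi} on an orbit. By cocompactness it satisfies \eqref{eq.qi} everywhere, after increasing $A$.
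\end{proof}

\section{Questions and future directions}\label{sec.questions}

In the cases of Theorem~\ref{thm.BR}, Brody and Reyes obtain cubulations with a single orbit of hyperplanes, whose limit sets are spheres. Our construction controls neither the number of orbits nor the topology of the walls.

\begin{question}
Can the cubulations in Theorem~\ref{thm.manifold} be chosen so that the hyperplane stabilizers have critical exponents arbitrarily close to $n-2$? A bound of this kind is needed to extend the results of \cite{BR} on random quotients.
\end{question}

\begin{question}
Is the set of metric structures of negative type closed in $\sD_G$? If it is, then by Theorem~\ref{thm.main} a metric structure on a cubulable group is approximable by cubulations exactly when it has a representative of negative type.
\end{question}

\end{document}
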